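# Soliton resolution for Schrödinger equations with a generic localized nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\partial_tu+\Delta u=W(x,|u|^2)u$ on $\mathbb R^d$, $1\le d\le5$, with $W$ smooth, energy-subcritical and compactly supported in $x$. For Baire-generic $W$, we prove that every global solution bounded in $H^1$ is asymptotically the sum of a free wave and a standing wave, with an error tending to zero in $\dot H^1$. No smallness, symmetry, sign or spectral assumption is made. For generic defocusing $W$, all $H^1$ solutions scatter, without any repulsivity assumption. We also prove scattering for $a(x)|u|^pu$ on the line for every $p>0$, when $a\ge0$ is repulsive and compactly supported.

## 1. Introduction

We study large solutions of
$$i\partial_tu+\Delta u=W(x,|u|^2)u,\qquad x\in\mathbb R^d, \tag{1.1}$$
where $W$ is real and localized in $x$. The soliton resolution conjecture predicts that bounded solutions split into radiation and standing waves. In the defocusing case there are no standing waves, so it predicts scattering.

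Some genericity is necessary. If $W=V(x)$ and $-\Delta+V$ has two eigenvalues, there are quasi-periodic counterexamples. The global attractor conjecture of Komech (see [8]) asserts that, for *generic* $U(1)$-invariant equations, solutions converge locally to the set of standing waves.

### Previous results

**Scattering.** Let $W=a(x)|u|^p$ with $a\ge0$ decaying. Baker and Murphy [2] proved $H^1$ scattering for $d=1$ and $p>2$, leaving $p=2$ open. Baker [1] treated $d=2$ and $p>0$. These results rest on Morawetz estimates and assume repulsivity, $x\cdot\nabla a\le0$. Harrop-Griffiths, Killip and Vişan [4] treated the one-dimensional cubic equation when $a=\delta$, or when $a$ is sufficiently concentrated depending on the data. Lafontaine and Shakarov [9] allow a trapping nonlinearity, but add damping.

**General bounded solutions.** Tao [16] constructed a compact attractor (modulo translations in the nonradial case) for a class of equations in dimensions $d\ge5$. Liu–Soffer, Soffer–Wu and Soffer–Stewart decompose solutions into a free wave and a weakly localized part; see [13, 14]. These works do not identify the non-radiating part with standing waves.

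That identification is known for small solutions under Fermi golden rule hypotheses (for example [15]), and for integrable or self-dual models; see [5] for a recent discussion. Komech and Komech [7] proved local attraction to standing waves for Klein–Gordon fields with point or mean-field nonlinearities. I know of no such large-data theorem for (1.1) with a general spatially distributed nonlinearity.

### New results

Fix $1\le d\le5$, an open ball $B$ centered at the origin, and an energy-subcritical exponent:
$$2<q<\infty,\qquad \gamma:=d\left(\tfrac12-\tfrac1q\right)<1.$$
Set
$$\|W\|_*=\sup_{x,s}\,(1+s)^{1-q/2}\big(|W|+|\nabla_xW|+s|\partial_sW|\big).$$
Let $\mathcal X$ be the space of real $W\in C^\infty(\mathbb R^d\times[0,\infty))$ that vanish for $x\notin B$ and have $\|W\|_*<\infty$. It is a Fréchet space under $\|\cdot\|_*$ and the seminorms of $C^m(\bar B\times[0,m])$, $m\ge1$. For $d\le3$ and $q=4$, it contains $V(x)+a(x)s$ for all real $V,a\in C_c^\infty(B)$.

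The energy and the set of standing-wave profiles are
$$E(u)=\int|\nabla u|^2+G(x,|u|^2)\,dx,\qquad G(x,s)=\int_0^sW(x,s')\,ds',$$
$$\mathcal S_W=\{Q\in H^1:\ -\Delta Q+W(x,|Q|^2)Q=\omega Q\text{ for some }\omega\in\mathbb R\}.$$
Note that $0\in\mathcal S_W$.

**Theorem 1 (soliton resolution).** *For every $W$ in a dense $G_\delta$ subset of $\mathcal X$, the following holds. If $u$ solves (1.1) and $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$, then there are $u_+\in H^1$ and an $H^1$-bounded family $Q(t)\in\mathcal S_W$ such that*
$$\lim_{t\to\infty}\big\|u(t)-e^{it\Delta}u_+-Q(t)\big\|_{\dot H^1}=0,\qquad E(Q(t))=E(u)-\|\nabla u_+\|_2^2 .$$
*Moreover:*

*(a) If $d=1$, one can take $Q(t)=e^{i\theta(t)}Q_+$ for a single profile $Q_+$.*

*(b) If $d=5$, the convergence holds in $H^1$.*

By interpolation, the error also tends to zero in $L^q$, and in $L^\infty$ if $d=1$. If $q<2+4/d$, all $H^1$ solutions are global and bounded, so the theorem describes every solution.

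Let $\mathcal X_+=\{W\in\mathcal X: W(x,0)=0,\ \partial_sW\ge0\}$ be the closed cone of defocusing nonlinearities.

**Theorem 2 (scattering without repulsivity).** *For every $W$ in a dense $G_\delta$ subset of $\mathcal X_+$, all $H^1$ solutions of (1.1) are global and scatter in $H^1$ as $t\to\pm\infty$.*

The next result involves no genericity. For compactly supported coefficients, it extends [2] to the critical power $p=2$ and to all lower powers.

**Theorem 3.** *Let $d=1$ and $p>0$. Let $a\ge0$ be Lipschitz and compactly supported, with $xa'(x)\le0$. Then all $H^1$ solutions of $i\partial_tu+\partial_x^2u=a(x)|u|^pu$ scatter in $H^1$ as $t\to\pm\infty$.*

Theorems 1 and 2 follow from a rigidity theorem. Call a solution $u\in L^\infty(\mathbb R;H^1)$ **nonradiative** if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. Every solution with precompact orbit in $H^1$, such as a breather, is nonradiative.

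**Theorem 4 (rigidity).** *For every $W$ in a dense $G_\delta$ subset of $\mathcal X$, every nonradiative solution has the form $e^{-i\omega t}Q(x)$. The same holds with $\mathcal X_+$ in place of $\mathcal X$.*

The generic theorems do not decide any prescribed equation, such as a pure power with a given trapping coefficient. Also, for $d\le4$, Theorem 1 does not exclude that the error retains mass at frequencies tending to zero.

### Idea of the proof

We add to $W$ a tiny perturbation proportional to $\cos(\lambda|u|^2)$ and concentrated near a point $x_0$. If $|u(t,x_0)|$ varies in time, this term oscillates at time frequency comparable to $\lambda$. It then emits radiation of size a fixed negative power of $\lambda$.

The original nonlinearity is smooth, so on its own it produces only $O(\lambda^{-\infty})$ at that frequency. Its response to the perturbation is smaller than the emitted wave, by local smoothing. Hence the emission cannot be cancelled. Baire's theorem then shows that, generically, nonradiative solutions have time-independent modulus on $B$.

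That nonlinear harmonics cause radiation is a classical idea [7, 12, 15]. The new point is a way to detect this radiation for all solutions at once, with no information about their time dependence.

## 2. Reduction to nonradiative solutions

Call $W$ *admissible* if it is real, continuous, zero for $x\notin B$, locally Lipschitz on $\{s>0\}$, and $\|W\|_*<\infty$. Write $f_W(u)=W(x,|u|^2)u$ and $\langle f,g\rangle=\int f\bar g$. Constants may depend on $d$, $q$ and $B$.

On bounded subsets of $H^1$, Hölder's inequality gives
$$\|f_W(u)-f_W(v)\|_{q'}\lesssim\|W\|_*\|u-v\|_{L^q(B)},\qquad \|\nabla f_W(u)\|_{q'}\lesssim\|W\|_*(1+\|\nabla u\|_q). \tag{2.1}$$
Kato's local theory [3, Chapter 4] therefore applies. Solutions exist for a time depending on the $H^1$ norm, are unique, and conserve mass and energy. If $u$ is bounded in $H^1$ for $t\ge0$, then the local Strichartz bounds and (2.1) show that $F=f_W(u)$ satisfies
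$$\sup_{t\ge0}\|\nabla F\|_{L^{2/\gamma}([t,t+1];L^{q'})}<\infty. \tag{2.2}$$

Let $\mathcal T=\{\varphi:\hat\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})\}$, a dense subspace of $L^2$. For $\varphi\in\mathcal T$, the wave $e^{it\Delta}\varphi$ decays on $B$ faster than any power of $t$. Since $F$ is bounded in $L^1(B)$,
$$\frac d{dt}\langle u(t),e^{it\Delta}\varphi\rangle=-i\langle F(t),e^{it\Delta}\varphi\rangle=O_\varphi(\langle t\rangle^{-2}). \tag{2.3}$$
The bound is uniform when $\|W\|_*$ and $\|u\|_{L^\infty H^1}$ are bounded. Thus $e^{-it\Delta}u(t)$ has a weak $H^1$ limit $u_+$ as $t\to\infty$. If $u$ is nonradiative, then
$$\iint F\,\overline{e^{it\Delta}\varphi}\,dx\,dt=0\qquad\text{for all }\varphi\in\mathcal T. \tag{2.4}$$

Let $\mathcal K(W,A)$ be the set of nonradiative solutions with $\|u\|_{L^\infty H^1}\le A$. It is invariant under time translation.

**Lemma 2.1.** *Let $W_n,W$ be admissible. Suppose that either*

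*(i) $\|W_n-W\|_*\to0$ and $u_n\in\mathcal K(W_n,A)$; or*

*(ii) $u_n=u(t_n+\cdot)$, where $t_n\to\infty$ and $u$ solves (1.1) with $\sup_{t\ge0}\|u(t)\|_{H^1}\le A$.*

*Then a subsequence converges to some $v\in\mathcal K(W,A)$, weakly in $H^1$ at each time and strongly in $C([-T,T];L^q(B))$ for every $T$.*

*Proof.* The derivatives $\partial_tu_n$ are bounded in $H^{-1}$. The Rellich and Arzelà–Ascoli theorems give the convergence, and (2.1) shows that $v$ solves (1.1).

In case (i), (2.3) gives $|\langle u_n(t),e^{it\Delta}\varphi\rangle|\le C_\varphi/|t|$. In case (ii), integrate (2.3) for $u_n$ over $[t,\infty)$ if $t>0$, and over $[-t_n,t]$ if $t<0$. This gives the same bound up to the error
$$|\langle e^{it_n\Delta}u_+,\varphi\rangle|+|\langle e^{it_n\Delta}u(0),\varphi\rangle|,$$
which tends to zero. The bound passes to $v$, so $v$ is nonradiative. ∎

**Lemma 2.2.** *In case (ii), put $r(t)=u(t)-e^{it\Delta}u_+$. Along the subsequence, $\nabla r(t_n)\to\nabla v(0)$ in $L^2$, and*
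$$E(v(0))=E(u)-\|\nabla u_+\|_2^2. \tag{2.5}$$
*If $d=5$, then $r(t_n)\to v(0)$ in $H^1$.*

*Proof.* We use the double Duhamel argument, as in [16]. Since $r(t_n)\rightharpoonup v(0)$, it suffices to prove convergence of norms. Put
$$D(t)=u(t)-e^{it\Delta}u(0)=-i\int_0^te^{i(t-s')\Delta}F(s')\,ds'.$$
Since $e^{-it\Delta}r(t)\rightharpoonup0$, we have $\|\nabla r\|_2^2=\langle\nabla r,\nabla D\rangle+o(1)$.

Let $\vartheta_N$, $N\in2^{\mathbb Z}$, be Littlewood–Paley projections, and let $L_N=-\Delta\vartheta_N$. Then $L_ND(t)\in\mathcal T$, so (2.3) gives
$$I_N(t):=\langle r(t),L_ND(t)\rangle=-\int_t^\infty\!\!\int_0^t\langle F(s),L_Ne^{i(s-s')\Delta}F(s')\rangle\,ds'\,ds. \tag{2.6}$$
By nonstationary phase, the kernel of $\vartheta_Ne^{i\tau\Delta}$ is bounded on $2B$ by
$$C_MN^d\langle N^2\tau\rangle^{-M}\qquad\text{if }N\le1\text{ or }\tau\ge N^{-1/2}, \tag{2.7}$$
for every $M$. For $L_N$ there is an extra factor $N^2$.

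Fix $N$. By dominated convergence, $I_N(t_n)$ tends to the corresponding integral for $f_W(v)$ over $s'<0<s$. That integral equals $\langle v(0),L_Nv(0)\rangle$. To see this, apply (2.6) to $v$ with initial time $-T$, and use $e^{iT\Delta}v(-T)\rightharpoonup0$.

We next bound $I_N$ summably in $N$. For $N\le1$, trivially $|I_N|\lesssim N^2$. For $N>1$, the region $s-s'\ge N^{-1/2}$ contributes $O(N^{-1})$, by (2.7). On the remaining region, the dispersive estimate bounds the integrand by
$$C(s-t)^{-\gamma/2}(t-s')^{-\gamma/2}\|\nabla F(s)\|_{q'}\|\nabla F(s')\|_{q'}.$$
By Hölder's inequality and (2.2), this region contributes $O(N^{-(1-\gamma)})$. Summing in $N$ gives $\|\nabla r(t_n)\|_2\to\|\nabla v(0)\|_2$.

Identity (2.5) follows from $\|\nabla u\|_2^2=\|\nabla u_+\|_2^2+\|\nabla r\|_2^2+o(1)$ and the convergence of $u(t_n)$ in $L^q(B)$.

If $d=5$, repeat the argument with $L_N=\vartheta_N$. Now (2.7) gives $|I_N|\lesssim N^{d-4}=N$ for $N\le1$, while trivially $|I_N|\lesssim N^{-2}$ for $N>1$. ∎

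Let $\Omega(u)$ be the set of weak $H^1$ limit points of $u(t)$ as $t\to\infty$. It is nonempty, bounded and weakly connected. By the two lemmas:

- each element of $\Omega(u)$ is the initial value of a nonradiative solution and has the energy (2.5);
- $r(t)$ approaches $\Omega(u)$ in $\dot H^1$, and in $H^1$ if $d=5$.

## 3. Regularity of nonradiative solutions

Call $u\in L^\infty(\mathbb R;L^2)$ *outgoing with source* $F\in L^\infty(\mathbb R;H^{-1})$ if $(i\partial_t+\Delta)u=F$ and $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to-\infty$.

Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$$S_\tau F(t)=-i\int_0^\infty\chi(\sigma/\tau)e^{i\sigma\Delta}F(t-\sigma)\,d\sigma .$$
Integration by parts gives
$$S_TF(t)=u(t)+T^{-1}\int\chi'(\sigma/T)e^{i\sigma\Delta}u(t-\sigma)\,d\sigma.$$
Thus $S_TF\to u$ in distributions as $T\to\infty$, and
$$u=S_\tau F+u^\tau,\qquad u^\tau=\lim_{T\to\infty}(S_T-S_\tau)F. \tag{3.1}$$

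Let $\Gamma_\sigma(x)=(4\pi i\sigma)^{-d/2}e^{i|x|^2/4\sigma}$. Direct differentiation shows the following, uniformly in $T\ge\tau$.

**(K)** The convolution kernel of $\nabla_{t,x}(S_T-S_\tau)$ is supported in $\sigma\ge\tau$. It equals $\Gamma_\sigma(x)$ times a polynomial in $x$ of degree at most two, with coefficients $O(\sigma^{-1}+\sigma^{-2})$.

**Lemma 3.1.** *The solutions $u\in\mathcal K(W,A)$, with $W$ admissible and $\|W\|_*\le A$, are uniformly bounded and equicontinuous on $\mathbb R\times2\bar B$.*

*Proof.* Increasing $q$ decreases $\|W\|_*$, and $q=3$ is subcritical for $d\le5$. So we may assume $q\ge3$.

By (K), $|\partial_tu^\tau|\le C_\tau$ on $\mathbb R\times3B$. Write $\delta_hu=u(\cdot+h)-u$. The dispersive estimate, (2.1) and (3.1) give
$$\|\delta_hu\|_{L^\infty L^q(3B)}\le C\tau^{1-\gamma}\|\delta_hu\|_{L^\infty L^q(B)}+C_\tau|h|.$$
Taking $\tau$ small, we find that $\partial_tu$ is bounded in $L^\infty L^3(3B)$.

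Now $-\Delta u=i\partial_tu-Vu$, where $V=W(x,|u|^2)$ is bounded in $L^{q/(q-2)}=L^{d/(2\gamma)}$. Start from $u\in L^q$ and apply interior elliptic estimates and Sobolev embedding on shrinking balls. Since $3>d/2$, each application lowers the reciprocal of the integrability exponent of $u$ by any amount less than $2(1-\gamma)/d$, until $u$ is bounded.

It follows that $u(t)$ is bounded in $W^{2,3}(2B)\subset C^{1/3}(2\bar B)$. Together with the bound on $\partial_tu$, this gives equicontinuity. ∎

We use the weighted norms
$$\|g\|_\pm=\sup_t\|\langle x\rangle^{\pm5}g(t)\|_{L^2}$$
and two kinds of space-time Fourier multipliers, with parameters $\mu,\lambda\gtrsim1$.

- $P_\mu$ has symbol $\chi(|(\omega,\xi)|/\mu)$.
- A *$\lambda$-projection* $\Pi$ has symbol $\pi(\omega/\lambda,\xi/\sqrt\lambda)$, for a fixed $\pi\in C_c^\infty(\{\omega\ne0\})$.

Their kernels are rescaled Schwartz functions, so they are uniformly bounded in both norms. Taylor's formula and Minkowski's inequality give
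$$\|(1-P_\mu)g\|_\pm\lesssim_m\mu^{-m}\|\nabla_{t,x}^mg\|_\pm,\qquad\|\Pi g\|_\pm\lesssim_m\lambda^{-m}\|\partial_t^mg\|_\pm, \tag{3.2}$$
$$\|\Pi g\|_+\lesssim\lambda^{d/4}\|g\|_{L^\infty L^1}\quad\text{if }\operatorname{supp}g\subset\mathbb R\times\bar B. \tag{3.3}$$

**Lemma 3.2 (local smoothing).** *Let $u$ be outgoing with source $F$, where $\|F\|_+<\infty$. Let $\Pi,\Pi'$ be $\lambda$-projections with $\Pi\Pi'=\Pi$. Then*
$$\|(1-P_\mu)u\|_-\lesssim\mu^{-1/2}\|(1-P_{\mu/2})F\|_+,\qquad\|\Pi u\|_-\lesssim\lambda^{-1/2}\|\Pi'F\|_+.$$

*Proof.* Since $\langle x\rangle^{-3}\in L^2$, unitarity and the dispersive estimate give
$$\|\langle x\rangle^{-3}e^{i\sigma\Delta}\langle x\rangle^{-3}\|_{L^2\to L^2}\lesssim\langle\sigma\rangle^{-1/2}.$$
Expand the polynomial in (K), evaluated at $x-y$, into monomials. For $\tau\lesssim1$ we obtain
$$\|\nabla_{t,x}u^\tau\|_-\lesssim\|F\|_+\int_\tau^\infty(\sigma^{-1}+\sigma^{-2})\langle\sigma\rangle^{-1/2}d\sigma\lesssim\tau^{-1}\|F\|_+.$$
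Also $\|S_\tau F\|_-\lesssim\tau\|F\|_+$. Using (3.1) and (3.2) with $\tau=\mu^{-1/2}$ or $\tau=\lambda^{-1/2}$ proves both estimates with $\|F\|_+$ on the right.

By dominated convergence, convolution with a Schwartz function preserves the outgoing property. Apply the estimates just proved to $(1-P_{\mu/2})u$ and to $\Pi'u$, respectively. ∎

**Lemma 3.3.** *Let $W\in\mathcal X$. Let $u$ be outgoing with source $f_W(u)+h$, and suppose $\|u\|_{L^\infty L^2}+\|u\|_{L^\infty(\mathbb R\times2B)}\le A$. For every integer $M\ge1$,*
$$\|(1-P_\mu)u\|_-\le C\big(\mu^{-M}+\|h\|_+\big)\qquad(\mu\ge1).$$
*The constant depends only on $M$, $A$ and the $C^{4M^2}$ norm of $W$ on $\bar B\times[0,S]$, where $S=S(A)$.*

*Proof.* Call the left side $e(\mu)$. The bounds on $u$ and the rapid decay of the kernel of $P_\nu$ imply
$$|\partial^\alpha_{t,x}P_\nu u|\le C_\alpha A\nu^{|\alpha|}\quad\text{on }\mathbb R\times\bar B,\qquad\nu\ge1. \tag{3.4}$$
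Take $\nu=\mu^{1-1/(4M)}$. By the chain rule and (3.2),
$$\|(1-P_{\mu/2})f_W(P_\nu u)\|_+\lesssim(\nu/\mu)^{4M^2}=\mu^{-M}.$$
Also $\|f_W(u)-f_W(P_\nu u)\|_+\lesssim e(\nu)$. Lemma 3.2 therefore gives
$$e(\mu)\lesssim\mu^{-1/2}\big(e(\nu)+\mu^{-M}+\|h\|_+\big).$$
Since $\nu^{-M}=\mu^{1/4-M}$, the ratio $\tilde e(\mu)=e(\mu)/(\mu^{-M}+\|h\|_+)$ satisfies
$$\tilde e(\mu)\le C\mu^{-1/4}\tilde e(\nu)+C.$$
For $\mu\ge\mu_0$ the coefficient of $\tilde e(\nu)$ is at most $1/2$. On $[1,\mu_0]$ we have $\tilde e\lesssim A\mu_0^M$. Iteration bounds $\tilde e$ on $[1,\infty)$. ∎

Bernstein's inequality gives, for $\mu\ge2$,
$$|\partial^\alpha_{t,x}(P_{2\mu}-P_\mu)u|\lesssim\mu^{|\alpha|+d/2}e(\mu/2)\quad\text{on }\mathbb R\times\bar B.$$
Taking $h=0$ and $M=6$, and summing over dyadic $\mu$, we obtain the following.

**Corollary 3.4.** *Let $W$ range over a subset of $\mathcal X$ that is bounded in $\|\cdot\|_*$ and in $C^{144}_{\rm loc}$. Then the solutions in $\mathcal K(W,A)$ are uniformly bounded in $C^3(\mathbb R\times\bar B)$.*

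## 4. A perturbation that forces radiation

Fix $W\in\mathcal X$, a point $x_0\in B$, a real $\psi\in C_c^\infty((0,\infty))$ and an integer $K\ge300$. Choose $0\le\phi\in C_c^\infty(\mathbb R^d)$ with $\int\phi=1$. For large $\lambda$, set
$$\epsilon=\lambda^{-K},\qquad\phi_\lambda(x)=\lambda^{2d}\phi(\lambda^2(x-x_0)),$$
$$W_\lambda(x,s)=W(x,s)+\epsilon\,\phi_\lambda(x)\psi(s)\cos(\lambda s). \tag{4.1}$$
The perturbation is supported in a fixed compact subset of $B\times(0,\infty)$, and
$$\|W_\lambda-W\|_{C^m}\lesssim_m\lambda^{2d+2m-K}. \tag{4.2}$$

**Proposition 4.1.** *Let $\lambda\to\infty$ along a sequence. Suppose $u_\lambda\in\mathcal K(W_\lambda,A)$ converges to $v$ as in Lemma 2.1. Then $\rho(t)=|v(t,x_0)|^2$ is $C^2$ and*
$$\psi(\rho(t))\,\rho'(t)=0\qquad\text{for all }t.$$

*Proof.* By (4.2) and Corollary 3.4, the $u_\lambda$ are bounded in $C^3(\mathbb R\times\bar B)$. Hence $u_\lambda\to v$ locally in $C^2$ on this set.

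Suppose the conclusion fails. After a time translation, $\psi(\rho(0))\ne0$ and $c:=\rho'(0)\ne0$. Write $u=u_\lambda$ and $f=f_W$, and put
$$\rho_\lambda(t)=|u(t,x_0)|^2,\qquad c_\lambda=\rho_\lambda'(0)\to c.$$
The source of $u$ is $f(u)+h$, where
$$h=\epsilon\,\phi_\lambda\,\psi(|u|^2)\cos(\lambda|u|^2)\,u,\qquad\|h\|_{L^\infty L^1}\lesssim\epsilon,\qquad\|h\|_+\lesssim\epsilon\lambda^d.$$
We shall contradict (2.4). All constants below are independent of $\lambda$.

**Step 1: linearization around a slowly varying function.** Put $U=P_{\lambda^{1/4}}u$ and $w=u-U$. Apply Lemma 3.3 to the fixed smooth nonlinearity $W$, with forcing $h$ and $M=4K$. This gives $\|w\|_-\lesssim\epsilon\lambda^d$.

Both $u$ and $U$ are bounded on $\mathbb R\times B$. Taylor's formula therefore gives
$$f(u)=f(U)+b_1w+b_2\bar w+R,\qquad\|R\|_{L^\infty L^1}\lesssim\epsilon^2\lambda^{2d}\le\epsilon\lambda^{-1/2}, \tag{4.3}$$
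where $b_1=\partial_zf(U)$ and $b_2=\partial_{\bar z}f(U)$. The functions $f(U),b_1,b_2$ are supported in $\mathbb R\times\bar B$. By (3.4), their derivatives of any order $m$ are $O_m(\lambda^{m/4})$.

**Step 2: the smooth nonlinearity is small at the radiating frequencies.** Choose $\lambda$-projections $\Pi_0,\Pi_1,\dots$ with real, even symbols $\pi_j$ such that:

- $\pi_0=1$ near $\{|\omega|=|c|=|\xi|^2\}$;
- $\pi_{j+1}=1$ near $\operatorname{supp}\pi_j$.

These operators commute with complex conjugation. Put $y_j=\|\Pi_jf(u)\|_+$. We claim that
$$y_0\lesssim\epsilon\lambda^{d/4-1/2}. \tag{4.4}$$

First, for $b\in\{b_1,b_2\}$ and every $L$,
$$\big\|\Pi_j\big(b\,(1-\Pi_{j+1})g\big)\big\|_+\lesssim_{j,L}\lambda^{-L}\|g\|_-. \tag{4.5}$$
Indeed, $(1-P_{\lambda^{1/3}})b=O(\lambda^{-L}\langle x\rangle^{-10})$, by the derivative bounds on $b$. The contribution of $P_{\lambda^{1/3}}b$ vanishes for large $\lambda$, because multiplication by it shifts frequencies by only $O(\lambda^{1/3})=o(\lambda^{1/2})$.

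Next, $\|\Pi_jf(U)\|_+\lesssim\lambda^{-L}$ by (3.2), and $\Pi_{j+1}w=\Pi_{j+1}u$ for large $\lambda$. So (4.3), (4.5) and (3.3) give
$$y_j\lesssim_j\|\Pi_{j+1}u\|_-+\epsilon\lambda^{d/4-1/2}.$$
By Lemma 3.2 and (3.3),
$$\|\Pi_{j+1}u\|_-\lesssim_j\lambda^{-1/2}\big(y_{j+2}+\epsilon\lambda^{d/4}\big).$$
Hence
$$y_j\lesssim_j\lambda^{-1/2}y_{j+2}+\epsilon\lambda^{d/4-1/2}.$$
Since $y_j\lesssim_j1$, iterating $2K+1$ times proves (4.4).

**Step 3: a free wave focused at $x_0$.** Let $J(x)$ be the average of $e^{ix\cdot\theta}$ over unit vectors $\theta$; for $d=1$ this is $\cos x$. Then $J(0)=1$ and $\Delta J=-J$. By stationary phase, $J$ and each of its derivatives are $O(\langle x\rangle^{-(d-1)/2})$.

For $g\in C_c^\infty(\mathbb R)$, to be chosen below, define
$$\Psi(t,x)=\int g(\eta)\,e^{-ik(\eta)^2t}J\big(k(\eta)(x-x_0)\big)\,d\eta,\qquad k(\eta)=\big(\lambda|c_\lambda|+\sqrt\lambda\,\eta\big)^{1/2}.$$
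For large $\lambda$, we have $\Psi=e^{it\Delta}\varphi$ for some $\varphi\in\mathcal T$, and $\Pi_0\Psi=\Psi$.

On $\operatorname{supp}g$ we have $k\sim\sqrt\lambda$ and $k',k''=O(1)$. Two integrations by parts in $\eta$ give
$$|\Psi(t,x)|\lesssim\langle x\rangle^2\,\langle\sqrt\lambda\,t\rangle^{-2}\,\langle\sqrt\lambda\,(x-x_0)\rangle^{-(d-1)/2}. \tag{4.6}$$
Consequently $\|\langle x\rangle^{-5}\Psi\|_{L^1_tL^2_x}\lesssim\lambda^{-1/2-(d-1)/4}$. Combining this with (4.4),
$$\Big|\iint f(u)\bar\Psi\Big|=\Big|\iint(\Pi_0f(u))\bar\Psi\Big|\lesssim\epsilon\lambda^{-3/4}. \tag{4.7}$$

**Step 4: the perturbation contributes more.** Substitute $t=\tau/\sqrt\lambda$. On $\operatorname{supp}\phi_\lambda$ we have $|x-x_0|\lesssim\lambda^{-2}$. Uniformly for such $x$ and bounded $\tau$, the $C^3$ bound gives
$$\lambda|u|^2=\lambda\rho_\lambda(0)+\sqrt\lambda\,c_\lambda\tau+\tfrac12\rho''(0)\tau^2+o(1),$$
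$$\psi(|u|^2)u=\psi(\rho(0))v(0,x_0)+o(1).$$
Also
$$\bar\Psi=e^{i\sqrt\lambda|c_\lambda|\tau}\,\overline{\hat g(\tau)}+o(1),\qquad\hat g(\tau)=\int g(\eta)e^{-i\eta\tau}d\eta.$$
By (4.6) and dominated convergence, the errors remain $o(1)$ after integration in $\tau$.

Let $\varsigma=\operatorname{sgn}c$, and write $\cos\Theta=\frac12(e^{-i\varsigma\Theta}+e^{i\varsigma\Theta})$ with $\Theta=\lambda|u|^2$. In the first term, the rapid oscillation cancels that of $\bar\Psi$. The second term carries the factor $e^{2i\sqrt\lambda|c_\lambda|\tau}$, and its integral tends to zero by the Riemann–Lebesgue lemma. Therefore
$$\frac{\sqrt\lambda}{\epsilon}\Big|\iint h\bar\Psi\Big|\longrightarrow\frac12|\psi(\rho(0))|\sqrt{\rho(0)}\,\Big|\int e^{-i\varsigma\rho''(0)\tau^2/2}\,\overline{\hat g(\tau)}\,d\tau\Big|.$$

Here $\rho(0)>0$, since $\psi(\rho(0))\ne0$. The functions $\hat g$ are dense in the Schwartz space, so we can fix $g$ for which the last integral is nonzero. Then
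$$\Big|\iint h\bar\Psi\Big|\gtrsim\epsilon\lambda^{-1/2}.$$
But (2.4) says that $\iint(f(u)+h)\bar\Psi=0$. For large $\lambda$ this contradicts (4.7). ∎

## 5. Proof of Theorem 4

**Generically, the modulus is stationary on $B$.** Let $A\in\mathbb N$, let $x_0\in B\cap\mathbb Q^d$, and let $0<\alpha<\beta$ be rational. Define $\mathcal B=\mathcal B(A,x_0,\alpha,\beta)$ as the set of $W\in\mathcal X$ for which there are $u\in\mathcal K(W,A)$ and $t_1,t_2\in[0,1]$ with
$$|u(t_1,x_0)|^2\le\alpha,\qquad|u(t_2,x_0)|^2\ge\beta. \tag{5.1}$$
By Lemmas 2.1 and 3.1, $\mathcal B$ is closed.

Suppose $W$ is an interior point of $\mathcal B$. Take $\psi=1$ on $[\alpha,\beta]$ in (4.1). A basic neighborhood of $W$ involves only finitely many seminorms. So by (4.2) we can fix $K$ such that $W_\lambda\in\mathcal B$ for all large $\lambda$.

Choose corresponding solutions $u_\lambda$, and pass to a limit $v$ using Lemmas 2.1 and 3.1. Then $v$ satisfies (5.1). Hence $\rho(t)=|v(t,x_0)|^2$ has nonzero derivative at some time when $\rho\in(\alpha,\beta)$. This contradicts Proposition 4.1, so $\mathcal B$ is nowhere dense.

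The same argument shows that $\mathcal B\cap\mathcal X_+$ is nowhere dense in $\mathcal X_+$. One first adds to $W$ a small positive multiple of $\zeta(x)s/(1+s)$, where $0\le\zeta\in C_c^\infty(B)$ and $\zeta(x_0)>0$. Then $\partial_sW$ has a positive lower bound near $\{x_0\}\times\operatorname{supp}\psi$, so $W_\lambda\in\mathcal X_+$ for large $\lambda$.

By Baire's theorem, the complement of these countably many sets is a dense $G_\delta$ in $\mathcal X$, and its intersection with $\mathcal X_+$ is a dense $G_\delta$ in $\mathcal X_+$. Let $W$ belong to this complement, and let $u$ be nonradiative. By time translation and continuity, $|u(t,x)|$ is independent of $t$ for every $x\in B$.

**Stationary modulus implies a single frequency.** The potential $V(x)=W(x,|u(t,x)|^2)$ is now bounded, compactly supported and independent of time. Thus $u(t)=e^{-itH}u(0)$ with $H=-\Delta+V$. We use the following classical facts about such operators [11, Chapter XIII]:

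- $H$ has finitely many eigenvalues, and none is positive.
- Its eigenfunctions are continuous and cannot vanish on a nonempty open set.
- If $g$ is orthogonal to all eigenfunctions, then $e^{-it\Delta}e^{-itH}g$ converges strongly in $L^2$ as $t\to\infty$.

The eigenfunction components of $u(0)$ contribute zero to the weak limit of $e^{-it\Delta}u(t)$. Since that limit vanishes, the third fact shows that $u(0)$ has no other component. Hence, unless $u=0$,
$$u=\sum_{j=1}^ne^{-i\omega_jt}Q_j,\qquad\omega_1<\dots<\omega_n,\qquad HQ_j=\omega_jQ_j,\quad Q_j\ne0.$$

If $n\ge2$, the coefficient of $e^{i(\omega_n-\omega_1)t}$ in $|u|^2$ is $Q_1\overline{Q_n}$. It must vanish on $B$, which contradicts the second fact. So $n=1$. ∎

## 6. Proof of Theorem 1

For $W$ as in Theorem 4, we have $\Omega(u)\subset\mathcal S_W$. Choose $Q(t)\in\Omega(u)$ nearly minimizing the distance to $r(t)$. The conclusions at the end of Section 2 then give everything except part (a).

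For (a), let $d=1$ and $B=(-R,R)$. We must exclude drift along a continuum of standing waves of equal energy.

Solving the equation outside $B$ shows that a nonzero $Q\in\mathcal S_W$ has $\omega=-k^2$ with $k>0$, and
$$Q'(\pm R)\pm kQ(\pm R)=0. \tag{6.1}$$
By ODE uniqueness, $Q$ is real up to a constant phase. For real $Q$,
$$E(Q)=\int_B\big(Q'^2+G(x,Q^2)\big)dx+\tfrac k2\big(Q(R)^2+Q(-R)^2\big). \tag{6.2}$$

**Lemma 6.1.** *Fix $A>0$, $x_0\in B$ and $0<s_1<s_2$. Let $\mathcal C$ be the set of $W\in\mathcal X$ admitting $Q_1,Q_2\in\mathcal S_W$ with*
$$\|Q_j\|_{H^1}\le A,\qquad Q_j(x_0)=\sqrt{s_j},\qquad E(Q_1)=E(Q_2).$$
*Then $\mathcal C$ is closed and nowhere dense.*

*Proof.* Encode such a pair by $z=(k_1,Q_1'(x_0),k_2,Q_2'(x_0))\in\mathbb R^4$, and let $Z(W)$ be the set of these parameters.

Suppose $W_n\to W$ and $z_n\in Z(W_n)$. The profiles are uniformly bounded, and $k_j^2\le\sup_x|W_n(x,Q_j^2)|$. So the profiles are bounded in $C^2$, and a subsequence converges in $C^1_{\rm loc}$. The limits are nonzero $H^1$ profiles for $W$, so their decay rates $k_j$ are positive. Their energies agree by (6.2). Thus a subsequence of $z_n$ converges to a point of $Z(W)$. In particular, $\mathcal C$ is closed and $Z(W)$ is compact.

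Given $z$, solve $Q_j''=(W(x,Q_j^2)+k_j^2)Q_j$ with the prescribed data at $x_0$. Let $\Phi(W,z)\in\mathbb R^5$ consist of the four boundary expressions in (6.1) and the difference of the two expressions (6.2). This map is defined near each $(W,z)$ with $z\in Z(W)$, and vanishes at such points. We claim that at these points its derivative in $W$ maps $C_c^\infty(B\times(0,\infty))$ onto $\mathbb R^5$.

By variation of constants, the variation of $Q_j'(R)+k_jQ_j(R)$ is
$$\int_{x_0}^R\delta W(x,Q_j^2)\,Q_j\,\zeta_j\,dx,$$
where $\zeta_j$ solves the linearized ODE with $\zeta_j(R)=1$ and $\zeta_j'(R)=-k_j$. The zeros of $\zeta_j$ are isolated. Choose $x>x_0$ close to $x_0$ with $\zeta_j(x)\ne0$, and let $\delta W$ be a small nonnegative bump at $(x,Q_j(x)^2)$ that avoids the graph of the other squared profile. This changes that boundary expression and none of the other three. The left endpoint is handled in the same way.

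Finally, take a nonnegative bump near $(x_0,(s_1+s_2)/2)$ lying strictly between the graphs of $Q_1^2$ and $Q_2^2$. It changes neither profile. It changes $E(Q_2)$ by $\iint\delta W\,dx\,ds$ and leaves $E(Q_1)$ unchanged. This proves the claim.

By compactness of $Z(W)$, there is a finite-dimensional space $L$ of perturbations such that $(\ell,z)\mapsto\Phi(W+\ell,z)$ is a smooth submersion on a neighborhood of $\{0\}\times Z(W)$. Its zero set there is a manifold of dimension $\dim L-1$, whose projection to $L$ has measure zero. By the subsequence argument above, this neighborhood contains $\{\ell\}\times Z(W+\ell)$ for all small $\ell$. Thus $W+\ell\notin\mathcal C$ for almost every small $\ell$. ∎

Remove from the generic set the countably many sets $\mathcal C$ with $A,x_0,s_1,s_2$ rational. For rational $x_0\in B$, the function $Q\mapsto|Q(x_0)|^2$ is weakly continuous on the connected set $\Omega(u)$, where the energy is constant. If this function were nonconstant, it would take two distinct positive rational values. After adjusting phases, this would put $W$ in one of the removed sets.

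Hence all elements of $\Omega(u)$ have the same modulus on $B$. If that modulus is zero, then $\Omega(u)=\{0\}$. Otherwise, any two elements agree up to a constant phase on an interval where they do not vanish. They then have the same frequency, and ODE uniqueness shows that they agree everywhere up to that phase. This proves (a). ∎

## 7. Scattering: proofs of Theorems 2 and 3

If $W\ge0$, conservation of mass and energy makes every $H^1$ solution global and bounded. By time reversal, it suffices to consider $t\to+\infty$.

**Lemma 7.1.** *Let $W\ge0$ be admissible with $W(x,0)=0$. If $d=2$, assume also that $W\in\mathcal X$. If $\Omega(u)=\{0\}$, then $u$ scatters in $H^1$.*

*Proof.* Lemma 2.2 gives $\nabla r(t)\to0$ in $L^2$, so it suffices to prove scattering in $L^2$. Put $V=W(x,|u|^2)$ and $F=Vu$. By hypothesis, $u(t)\rightharpoonup0$ in $H^1$.

*Case $d\ge3$.* Rellich's theorem gives $V(t)\to0$ in $L^{q/(q-2)}(B)\subset L^{d/2}(B)$. The endpoint Strichartz estimate [6] on $[T,T']$ reads
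$$\|u\|_{L^2L^{2d/(d-2)}}\le C+C\sup_{t\ge T}\|V(t)\|_{d/2}\,\|u\|_{L^2L^{2d/(d-2)}}.$$
For large $T$ we absorb the last term. Then $F\in L^2([T,\infty);L^{2d/(d+2)})$, and $u$ scatters.

*Case $d=2$.* Here $|F|\lesssim1_B|u|^2(|u|+|u|^q)$, and $|u|+|u|^q\to0$ in $L^2(B)$. On $[T,T']$, Strichartz estimates give
$$\|u\|_{L^3L^6}\le C+C\|F\|_{L^{3/2}L^{6/5}}\le C+o_{T\to\infty}(1)\|u\|_{L^3L^6}^2.$$
A continuity argument bounds both norms on $[T,\infty)$, and $u$ scatters.

*Case $d=1$.* We adapt the positivity argument of [4, Proposition 3.1]. We have $\|V(t)\|_\infty\to0$. Fix a large $T$, let $T'>T$, and set
$$g=1_{[T,T']}F,\qquad g_0(t)=\int g\,dx,\qquad\mathcal P=\int_T^{T'}\!\!\int V|u|^2\,dx\,dt.$$
Then $\|g\|_{L^2_{t,x}}^2\le o_{T\to\infty}(1)\,\mathcal P$. Write $\tilde g(\omega)=(2\pi)^{-1/2}\int e^{i\omega t}g\,dt$, and put
$$I_\pm=\int_{\pm\omega>0}|\omega|^{-1/2}|\tilde g_0(\omega)|^2d\omega.$$

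Insert Duhamel's formula from time $T$ into $\mathcal P=\int\langle u,g\rangle\,dt$. The free term has modulus at most $2\|u\|_2^2$, because
$$\Big\|\int e^{-it\Delta}g\,dt\Big\|_2=\|e^{-iT'\Delta}u(T')-e^{-iT\Delta}u(T)\|_2\le2\|u\|_2.$$

At time frequency $\omega$, the Duhamel operator is $-(-\partial_x^2-\omega-i0)^{-1}$. For $k>0$, its kernel is
$$-\frac{e^{-k|x-y|}}{2k}\quad(\omega=-k^2),\qquad-\frac{ie^{ik|x-y|}}{2k}\quad(\omega=k^2).$$
On $B\times B$, these equal $-1/(2k)+O(1)$ and $-i/(2k)+O(1)$, uniformly in $k$. Plancherel's theorem, justified by exponentially damping the time kernel and passing to the limit, gives
$$\mathcal P+\tfrac12I_-+\tfrac i2I_+=O(\|u\|_2^2)+O(\|g\|_{L^2_{t,x}}^2).$$

Taking real and imaginary parts bounds $\mathcal P+I_-+I_+$ uniformly in $T'$. Let $T'\to\infty$. We obtain
$$F\in L^2([T,\infty)\times B),\qquad F_0:=1_{[T,\infty)}\int F\,dx\in\dot H^{-1/4}(\mathbb R).$$

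Now let $I\subset[T,\infty)$ be a bounded interval. Use Plancherel in $x$, the substitution $\omega=\xi^2$, and the bound $|e^{-ix\xi}-1|\lesssim\min(1,|\xi|)$ on $B$. This gives
$$\Big\|\int_Ie^{-it\Delta}F\,dt\Big\|_2\lesssim\|1_IF_0\|_{\dot H^{-1/4}}+\|F\|_{L^2(I\times B)}.$$
Multiplication by $1_I$ is uniformly bounded on $\dot H^{-1/4}$, because the Hilbert transform is bounded on $L^2(|\omega|^{-1/2}d\omega)$. Since $C_c^\infty$ is dense in $\dot H^{-1/4}$, the right side tends to zero as $\inf I\to\infty$. Hence $e^{-it\Delta}u(t)$ is Cauchy in $L^2$. ∎

**Proof of Theorem 2.** Take $W\in\mathcal X_+$ as in Theorem 4. A nonzero nonradiative solution would give an eigenfunction of $-\Delta+V$, with $V\ge0$ bounded and compactly supported. Such an operator has no positive eigenvalues, and its quadratic form excludes nonpositive ones. Thus $\Omega(u)=\{0\}$ for every solution, and Lemma 7.1 applies. ∎

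**Proof of Theorem 3.** The function $W=a(x)s^{p/2}$ is admissible, with $q=p+2$ and $B\supset\operatorname{supp}a$. We use Nakanishi's Morawetz identity [10], as in [2, Proposition 5.1]; it holds for every $p>0$. With $b=\sqrt{t^2+x^2}$, it reads
$$\frac d{dt}\int\big(2b_x\operatorname{Im}(\bar uu_x)+b_t|u|^2\big)dx=\int\Big(\frac{|(x+2it\partial_x)u|^2}{b^3}-b_{xxxx}|u|^2+\frac{2p\,b_{xx}a-4b_xa'}{p+2}|u|^{p+2}\Big)dx.$$
The differentiated quantity is bounded. Moreover $|b_{xxxx}|\lesssim t^{-3}$, $b_xa'\le0$, and $b_{xx}\gtrsim1/t$ on $B$ for $t\ge1$. Therefore
$$\int_1^\infty\!\!\int a|u|^{p+2}\,dx\,\frac{dt}t<\infty.$$

We can thus choose $t_n\ge2n$ with $\int_{t_n-n}^{t_n+n}\int a|u|^{p+2}\,dx\,dt\to0$. The limit $v$ given by Lemma 2.1 is then a nonradiative solution of the free equation, so $v=0$.

By (2.5), all elements of $\Omega(u)$ have the same energy as $v(0)$, namely zero. Since $a\ge0$, this forces $\Omega(u)=\{0\}$. Lemma 7.1 completes the proof. ∎
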